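\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Tor{\mathbb T}
\def\T{\boldsymbol T}
\def\eps{\varepsilon}
\def\Dom{\operatorname{Dom}}

\title{Weak mixing of PETs. Computation of the eigenfunctions for almost every parameter.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compose an arbitrary polytope exchange of a torus, in any dimension, with the translation by a vector $v$, and we find all its eigenfunctions for almost every $v$. The map is weakly mixing unless some nontrivial character of the torus is an eigenfunction for every $v$. We obtain the same kind of classification for piecewise isometries acting on frames, for translation manifolds and for billiards in rational polyhedra. These are the analogues in all dimensions of the theorems of Avila--Forni and of Arana-Herrera--Chaika--Forni. The proof needs no renormalization. It rests on an inequality for averages over the directions and on a logarithmic cutoff along the orbits.
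\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Background}

A polytope exchange transformation, or PET, cuts a domain into finitely many polytopes and rearranges them by translations. In dimension one it is an interval exchange, and the typical behavior is known. Almost every irreducible interval exchange is minimal \cite{Keane} and uniquely ergodic \cite{Masur,Veech}. By the theorem of Avila and Forni \cite{AF} it is also weakly mixing, unless it is a rotation. There are versions for almost every direction on a fixed translation surface: unique ergodicity is due to Kerckhoff, Masur and Smillie \cite{KMS}, and the criterion for weak mixing, which settled a conjecture of Gutkin, to Arana-Herrera, Chaika and Forni \cite{ACF}. Apart from minimality, these theorems were proved by renormalization. The last one also relies on the rigidity theorems of Eskin, Mirzakhani and Mohammadi.

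In higher dimension a renormalization is known only for special maps. We mention the examples of Adler, Kitchens and Tresser \cite{AKT}, of Hooper \cite{Hooper}, of Schwartz \cite{Schwartz} and of Alevy, Kenyon and Yi \cite{AKY}. Our starting point is the exchange of a square and a rectangle, for which B\'edaride and Bertazzon \cite{BB} describe the aperiodic set for almost every parameter. General results are few. The entropy is always zero \cite{GH,Buzzi}, and Haller \cite{Haller} gave a condition for the minimality of rectangle exchanges. Hooper \cite{Hooper} stresses how little is known about a typical polygon exchange. As far as we know, there is no general criterion for weak mixing, even in the plane.

A method without renormalization appeared recently for billiards. Two preprints of OpenAI \cite{O1,O2} show that the billiard in an irrational triangle is ergodic and weakly mixing. They build on the Cauchy--Riemann techniques of Forni \cite{Forni} and of Forni and Moll \cite{FM}. Three ideas used below are found there: one proves invariance in a direction transverse to the flow; one integrates by parts and then sums over the directions; and one discards the orbit segments, of length a small multiple of $1/\eps$, which come $\eps$-close to a singularity. Those preprints concern a surface, and an eigenvalue which is the same for all directions.

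In the problem of Avila and Forni the eigenvalue may change with the parameter, so eigenvalues cannot be excluded one at a time. We solve this problem for the PETs of a torus of any dimension. To do so we prove a statement on invariant functions whose hypotheses are stable under Cartesian products. In the absence of singularities it is essentially the theorem of Pugh and Shub \cite{PS}. Its proof uses a regularization different from that of \cite{O2}, which only requires a bound on the volume near the singular set.

\subsection{An informal description of the problem}

Take two disjoint small boxes $B$ and $B+a$ in the torus $\R^2/\Z^2$. Let $T$ exchange them and fix the other points. Then translate the whole torus by $v$.

\begin{center}
\begin{tikzpicture}[scale=2.2]
\fill[blue!30] (0.1,0.1) rectangle (0.3,0.35);
\fill[red!50] (0.5,0.4) rectangle (0.7,0.65);
\draw (0,0) rectangle (1,1);
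\draw[->] (1.1,0.5)--(1.5,0.5) node[midway,above]{$T$};
\begin{scope}[xshift=1.6cm]
\fill[red!50] (0.1,0.1) rectangle (0.3,0.35);
\fill[blue!30] (0.5,0.4) rectangle (0.7,0.65);
\draw (0,0) rectangle (1,1);
\draw[->] (1.1,0.5)--(1.5,0.5) node[midway,above]{$+v$};
\end{scope}
\begin{scope}[xshift=3.2cm]
\fill[red!50] (0.3,0.35) rectangle (0.5,0.6);
\fill[blue!30] (0.7,0.65) rectangle (0.9,0.9);
\draw (0,0) rectangle (1,1);
\end{scope}
\end{tikzpicture}
\end{center}

A character of the torus which equals $1$ at $a$ does not see the exchange, so it is an eigenfunction of the composed map. We show that for almost every $v$ there are no others. Hence the map is weakly mixing for almost every $v$ as soon as the multiples of $a$ are dense, however small the boxes are. Nothing in the argument depends on the particular exchange.

\subsection{Outline}

Section \ref{sec:def} contains the definitions and the statements. In Section \ref{sec:flat} we introduce flat systems, a common setting for all our examples, and we state the main tool, Proposition \ref{prop:main}. Its proof has two parts: an inequality in Section \ref{sec:ineq} and a regularization in Section \ref{sec:reg}. We compute the eigenfunctions in Section \ref{sec:eigen}. Section \ref{sec:families} deals with families of PETs and with unique ergodicity, and Section \ref{sec:examples} with examples. Two routine verifications are in the Appendix.

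%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Definition of the systems and first properties}\label{sec:def}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

An {\bf eigenfunction} of a measure preserving map $S$ is a nonzero $f\in L^2$ such that $f\circ S=e^{i\alpha}f$ for some real $\alpha$. For a flow we require $f\circ\phi_s=e^{i\alpha s}f$ for all $s$. The system is {\bf weakly mixing} if all its eigenfunctions are constant.

\subsection{PETs and piecewise isometries}

Let $\Lambda$ be a lattice of $\R^d$, let $\Lambda^*$ be the dual lattice, and let $\Tor=\R^d/\Lambda$ with its Lebesgue probability measure. We write $e_\xi(x)=e^{2\pi i\,\xi\cdot x}$.

\begin{definition}
Consider bounded open convex polytopes $P_1,\dots,P_k$ of $\R^d$ and isometries $x\mapsto A_ix+a_i$. Assume that the $P_i$ project injectively to $\Tor$, onto disjoint sets of total measure one, and that the same holds for the $A_iP_i+a_i$. The formula
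$$T(x)=A_ix+a_i\quad\text{for } x\in P_i$$
defines a {\bf piecewise isometry} of $\Tor$. It is a {\bf PET} if all the $A_i$ are the identity. In that case we put
$$T_v(x)=T(x)+v,\qquad \Gamma(T)=\{\xi\in\Lambda^*:\ \xi\cdot(a_i-a_j)\in\Z\ \text{ for all } i,j\}.$$
\end{definition}

By duality, $\Gamma(T)=\{0\}$ if and only if the differences $a_i-a_j$ generate a dense subgroup of $\Tor$.

For a general piecewise isometry we let the vector $v$ turn with the pieces. Let $G\subset O(d)$ be the closed group generated by the $A_i$, with its Haar probability measure. On $\Tor\times G$ we define
$$\T_0(x,g)=(T(x),A_ig)\ \text{ for } x\in P_i,\qquad S_v(x,g)=(x+gv,g),\qquad \T_v=S_v\circ\T_0 .$$
We call $\T_v$ the {\bf framed map}. It preserves the product measure, and it equals $T_v$ when $T$ is a PET.

An {\bf affine eigenfunction} is an eigenfunction of $\T_0$ of the form
\begin{equation}\label{eq:affine}
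f(x,g)=c(g)\,e_{g\xi}(x),\qquad c\in L^2(G),\quad G\xi\subset\Lambda^* .
\end{equation}

\begin{lemma}\label{lem:affine}
$\;$
\begin{enumerate}
\item For every $v$, a function of the form \eqref{eq:affine} is an eigenfunction of $\T_v$ if and only if it is an eigenfunction of $\T_0$.
\item For a PET, the affine eigenfunctions are the nonzero multiples of the $e_\xi$ with $\xi\in\Gamma(T)$.
\item The affine eigenfunctions with $\xi=0$ are the nonzero multiples of the continuous homomorphisms $\chi:G\to\mathbb C^*$ such that $\chi(A_1)=\dots=\chi(A_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point follows from $f\circ S_v=e_\xi(v)f$, and the second from the equality $e_\xi\circ T=e_\xi(a_i)e_\xi$ on $P_i$. If $\xi=0$, the eigenvalue equation says that $c(A_ig)=e^{i\alpha}c(g)$ for all $i$ and almost all $g$. The line $\mathbb Cc$ is then invariant under the left translations by the $A_i$, hence under all of $G$. So $c$ is proportional to a continuous homomorphism, which takes the value $e^{i\alpha}$ at each $A_i$. The converse is immediate.
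\end{proof}

\subsection{Families of PETs}

\begin{definition}
Let $\mathcal U$ be an open subset of $\R^\ell$. A {\bf family} is a collection $(T^p)_{p\in\mathcal U}$ of PETs of $\Tor$ with $k$ pieces, such that each $\overline{P_i(p)}$ is continuous in $p$ for the Hausdorff distance, and each $a_i(p)$ is an affine function of $p$ with rational coefficients in a basis of $\Lambda$.
\end{definition}

\begin{example}\label{ex:class}
Take a {\bf rectangle exchange} of $\R^d/\Z^d$, that is, a PET whose pieces are boxes parallel to the axes. On each axis, list the coordinates of the faces of the $P_i$. For each difference of two such coordinates, record its integer part and whether it is an integer. Do the same for the boxes $P_i+a_i$. The collections of boxes and vectors with these data form an open subset of a rational affine space. Each of them is again a rectangle exchange, since the faces keep the same cyclic order. This family is the {\bf combinatorial class} of the map. It is stable under $T\mapsto T_v$.
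\end{example}

We say that a PET is {\bf uniquely ergodic} if the Birkhoff averages of each continuous function converge to its Lebesgue integral, uniformly on the set of points whose forward orbit is defined. Each of these orbits is then dense.

\subsection{Translation manifolds}

Take finitely many compact convex polytopes of $\R^d$ with nonempty interiors, where $d\geq2$. Glue their facets in pairs by translations, two paired facets having opposite outer normals, and remove the faces of codimension at least two. If the result $N$ is connected, we call it a {\bf translation manifold}. Each $v\in\R^d$ defines a straight line flow almost everywhere on $N$. The {\bf periods} of $N$ are the vectors $\int_\gamma dx$, where $\gamma$ is a closed path. They form a subgroup of $\R^d$.

Now let $Q\subset\R^d$ be a polyhedron with connected interior, convex or not. Let $W$ be the group of affine isometries generated by the reflections in its facets. The polyhedron is {\bf rational} if the group $G$ of linear parts of $W$ is finite. The {\bf billiard flow in the direction} $v$ is then the billiard flow restricted to $Q\times Gv$.

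\subsection{Results of the paper}

\begin{theorem}\label{thm:pet}
Let $T$ be a PET of a torus of any dimension. For almost every $v$, the eigenfunctions of $T_v$ are exactly the nonzero multiples of the characters $e_\xi$ with $\xi\in\Gamma(T)$, and only the constants are invariant. Hence the following are equivalent:
\begin{itemize}
\item the differences $a_i-a_j$ generate a dense subgroup of $\Tor$;
\item $T_v$ is weakly mixing for at least one $v$;
\item $T_v$ is weakly mixing for almost every $v$.
\end{itemize}
The same holds for almost every $v$ on each line $v_0+\R u$ whose image in $\Tor$ is dense.
\end{theorem}

\begin{theorem}\label{thm:pwi}
Let $T$ be a piecewise isometry of a torus. For almost every $v$, the eigenfunctions of $\T_v$ are exactly the affine ones, and only the constants are invariant.
\end{theorem}

\begin{theorem}\label{thm:family}
Let $(T^p)_{p\in\mathcal U}$ be a family such that $\Gamma(T^p)=\{0\}$ for at least one $p$.
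\begin{enumerate}
\item The map $T^p_v$ is weakly mixing for almost every $(p,v)$.
\item For each $p$ in a residual subset of $\mathcal U$ and almost every $v$, the map $T^p_v$ is both weakly mixing and uniquely ergodic.
\end{enumerate}
\end{theorem}

In particular, in a combinatorial class of rectangle exchanges of the torus, either no map is weakly mixing or almost every map is.

\begin{theorem}\label{thm:manifold}
Let $N$ be a translation manifold. For almost every $v$, the eigenfunctions of the straight line flow are exactly the nonzero multiples of the functions $\exp\big(2\pi i\int^x\xi\cdot dx\big)$, where $\xi$ has an integer scalar product with every period. So the flow is weakly mixing for almost every $v$ if the periods are dense in $\R^d$, and for no $v$ otherwise.
\end{theorem}

\begin{corollary}\label{cor:billiard}
The billiard flow in a rational polyhedron is weakly mixing in almost every direction if and only if the translations contained in $W$ are dense in $\R^d$.
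\end{corollary}

For $d=2$ these two criteria are those of \cite{ACF}, of which we thus get an elementary proof.

\begin{remark}
Weak mixing cannot be replaced by mixing in these statements, because a product of circle exchanges is never mixing \cite{Katok}. We leave two questions open. We do not know whether $T_v$ is uniquely ergodic for \emph{every} $T$ and almost every $v$. And Theorem \ref{thm:pwi} says nothing about $v=0$, so it does not decide whether the aperiodic set of an irrational piecewise rotation has positive area \cite{Ashwin}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Flat systems}\label{sec:flat}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Notations}

For a vector field $Z$, we denote by $s\mapsto\phi^Z_sx$ the maximal integral curve through $x$.

\begin{definition}
A {\bf flat system} $(N,m,V,r)$ consists of a smooth manifold $N$, a smooth probability measure $m$, a finite dimensional normed space $V$ of commuting smooth vector fields with zero divergence for $m$, and a continuous function $r:N\to(0,\infty)$. We require, for some constant $K$:
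\begin{itemize}
\item[(F1)] $|r(\phi^Z_sx)-r(x)|\leq|sZ|$ for $Z\in V$, whenever $\phi^Z_sx$ is defined;
\item[(F2)] the set $\{r\geq\eps\}$ is compact for each $\eps>0$;
\item[(F3)] $m\{r<\eps\}\leq K\eps^2$ for each $\eps>0$.
\end{itemize}
\end{definition}

One should think of $r$ as the distance to a singular set of codimension two which has been removed.

\subsection{First properties}

\begin{lemma}\label{lem:flows}
Let $Y,Z\in V$.
\begin{enumerate}
\item The point $\phi^Z_sx$ is defined as soon as $|sZ|<r(x)$.
\item For $\rho,\ell>0$, the set of $x$ such that $r(\phi^Z_sx)<\rho$ for some $|s|\leq\ell$ has measure at most $4K\rho(\rho+2\ell|Z|)$.
\item Almost every integral curve of $Z$ is defined for all times, and $\phi^Z$ preserves $m$.
\item If $\phi^Z_ux$ is defined and $r(\phi^Z_ux)>|bY|$ for all $u$ between $0$ and $s$, then $\phi^Z_s\phi^Y_bx$ is defined and equals $\phi^Y_b\phi^Z_sx$.
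\item If $|sZ|+|bY|<r(x)$, then $\phi^Z_s\phi^Y_bx=\phi^Y_b\phi^Z_sx=\phi_1^{sZ+bY}x$.
\end{enumerate}
\end{lemma}

\begin{proof}
An integral curve which stops in finite time leaves every compact set, so $r$ tends to $0$ along it by (F2). With (F1) this gives the first point.

Each $\phi^Z_s$ is a measure preserving diffeomorphism between two open sets. Suppose that $Z\neq0$ and $r(\phi^Z_sx)<\rho$ with $|s|\le\ell$. By (F1), some multiple $u$ of $\rho/|Z|$ between $0$ and $s$ satisfies $r(\phi^Z_ux)<2\rho$. There are at most $1+2\ell|Z|/\rho$ multiples in $[-\ell,\ell]$, and each one accounts for a set of measure at most $4K\rho^2$. This proves the second point, the case $Z=0$ being (F3). The third follows by letting $\rho$ tend to $0$.

The map $\phi^Y_b$ is defined on $\{r>|bY|\}$ and preserves $Z$, since $[Y,Z]=0$. So it sends integral curves of $Z$ lying in this set to integral curves of $Z$, which is the fourth point. For the same reason the curve $u\mapsto\phi^Z_{us}\phi^Y_{ub}x$, $0\le u\le1$, has velocity $sZ+bY$. This gives the last point.
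\end{proof}

Thus $U^Z_sf=f\circ\phi^Z_s$ is a strongly continuous unitary group on $L^2(N)$. We denote its generator by $Z$ again. By the spectral theorem, $f$ belongs to the domain $\Dom(Z)$ if and only if $\|U^Z_sf-f\|/|s|$ stays bounded as $s\to0$, and this quotient then tends to $\|Zf\|$. Finally, $\Pi_Z$ is the orthogonal projection onto the functions invariant under $\phi^Z$.

\begin{lemma}\label{lem:product}
Let $(N,m,V,r)$ be a flat system. Equip $N\times N$ with the measure $m\otimes m$, the fields $(Z,Z)$ with norm $|Z|$ for $Z\in V$, and the function $\min(r(x),r(y))$. This is a flat system.
\end{lemma}

\begin{proof}
Conditions (F1) and (F2) are inherited, and (F3) holds with the constant $2K$.
\end{proof}

\subsection{The main proposition}

\begin{proposition}\label{prop:main}
Let $(N,m,V,r)$ be a flat system and let $Y\in V$. Call $Z\in V$ {\bf good} for $Y$ if every invariant function of $\phi^Z$ is invariant under $\phi^Y$, and every eigenfunction of $\phi^Z$ is an eigenfunction of $\phi^Y$.
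\begin{enumerate}
\item For each $X\in V$, the field $X+tY$ is good for almost every $t\in\R$.
\item Almost every $Z\in V$ is good.
\end{enumerate}
\end{proposition}

In the next two sections we fix $X$ and $Y$, and we may assume that $|Y|=1$. We write
$$Z_t=X+tY,\qquad \phi^t=\phi^{Z_t},\qquad U^t=U^{Z_t}.$$
We also fix a bounded interval $J$. For a measurable family $h=(h_t)_{t\in J}$ in $L^2(N)$ we put $\|h\|_J^2=\int_J\|h_t\|^2\,dt$. Functions are real valued until the last step of the proof.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An inequality for averages over the directions}\label{sec:ineq}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{One technical lemma}

We say that $h\in L^2(N)$ is {\bf regular} if it vanishes on $\{r<\eps\}$ for some $\eps>0$, and belongs to $\Dom(Y)\cap\Dom(Z_t)$ for some $t$.

\begin{lemma}\label{lem:parts}
A regular function $h$ belongs to $\Dom(Z_t)$ for every $t$, and $Z_th-Z_{t'}h=(t-t')Yh$. If $h$ and $h'$ are regular, then
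$$\langle Z_th,Yh'\rangle=\langle Yh,Z_th'\rangle .$$
\end{lemma}

\begin{proof}
Let $h$ vanish on $\{r<\eps\}$. If $|sZ_t|+|b|<\eps/2$, then almost everywhere
\begin{equation}\label{eq:commute}
U^t_sU^Y_bh=U^Y_bU^t_sh=h\circ\phi_1^{sZ_t+bY}.
\end{equation}
Indeed, on $\{r\geq\eps/2\}$ this is Lemma \ref{lem:flows}(5), and on $\{r<\eps/2\}$ the three functions vanish by (F1).

Choose $t$ with $h\in\Dom(Z_t)$. By \eqref{eq:commute} we have $U^{t'}_sh=U^t_sU^Y_{(t'-t)s}h$ for small $s$. Differentiation at $s=0$ gives the first assertion. Next, for any $t$ and small $s,b$, unitarity and \eqref{eq:commute} give
\begin{align*}
\langle(U^t_s-1)h,(U^Y_b-1)h'\rangle&=\langle(U^Y_{-b}-1)(U^t_s-1)h,h'\rangle\\
&=\langle(U^t_s-1)(U^Y_{-b}-1)h,h'\rangle=\langle(U^Y_{-b}-1)h,(U^t_{-s}-1)h'\rangle .
\end{align*}
We divide by $sb$ and let $s$ and $b$ tend to $0$.
\end{proof}

\subsection{Result}

For a family $h=(h_t)_{t\in J}$ of regular functions we write $Yh=(Yh_t)_{t\in J}$ and $Zh=(Z_th_t)_{t\in J}$. The family is {\bf admissible} if $h$, $Yh$ and $Zh$ are measurable and have finite norm $\|\cdot\|_J$. No continuity in $t$ is required.

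\begin{proposition}\label{prop:ineq}
Every admissible family satisfies
$$\Big\|\int_JYh_t\,dt\Big\|^2\leq2\pi\,\|Zh\|_J\,\|Yh\|_J .$$
\end{proposition}

\begin{proof}
Put $y_t=Yh_t$ and $z_t=Z_th_t$ for $t\in J$, and $y_t=z_t=0$ otherwise. For $t,t'\in J$, Lemma \ref{lem:parts} gives
$$\langle z_t,y_{t'}\rangle=\langle Yh_t,Z_th_{t'}\rangle=\langle y_t,z_{t'}\rangle+(t-t')\langle y_t,y_{t'}\rangle .$$
For $\sigma>0$ let $k_\sigma(u)=u/(u^2+\sigma^2)$. We multiply by $k_\sigma(t-t')$ and integrate over $J\times J$. Since $k_\sigma$ is odd, we find
$$\iint\frac{(t-t')^2}{(t-t')^2+\sigma^2}\,\langle y_t,y_{t'}\rangle\,dt\,dt'=2\int\langle z_t,(k_\sigma*y)_t\rangle\,dt .$$
The Fourier transform of $k_\sigma$ is $\tau\mapsto-i\pi\operatorname{sign}(\tau)e^{-\sigma|\tau|}$, whose modulus is at most $\pi$. By Plancherel's theorem, the right side is therefore at most $2\pi\|z\|_J\|y\|_J$. When $\sigma\to0$, the left side tends to $\|\int y_t\,dt\|^2$ by dominated convergence.
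\end{proof}

\begin{remark}
For a single Fourier mode on a torus, this is Carlson's inequality \cite{Carlson}. It is a form of the velocity averaging lemma \cite{GLPS}. The corresponding estimate for angular Fourier coefficients on a flat surface is used in \cite{FM,O1,O2}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Regularization of the invariant functions}\label{sec:reg}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

An invariant function is only measurable, so Proposition \ref{prop:ineq} does not apply to it. The next statement fills the gap.

\begin{proposition}\label{prop:reg}
Let $f:J\times N\to[-1,1]$ be a Borel function such that $U^t_sf_t=f_t$ for all $t\in J$ and $s\in\R$. For each $\eta>0$ there is an admissible family $h$ such that
$$\|h-f\|_J\leq\eta\qquad\text{and}\qquad\|Zh\|_J\,\|Yh\|_J\leq\eta .$$
\end{proposition}

We will smooth $f$ at scale $\eps$ in the direction $Y$, and cut it off near the orbit segments which pass close to the singular set. A cutoff at a single scale would only make the product of the two norms bounded. We spread it over $n$ dyadic scales to gain a factor $1/n$, as in the classical proof that a point of the plane has zero capacity.

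The parameters are an integer $n\geq2$ and two numbers $\kappa,\eps>0$ with $\eps^2\leq\kappa$. We put
$$L=\kappa/\eps,\qquad B=1+\sup_{t\in J}|Z_t|,\qquad C=4K(1+2B).$$

\subsection{A distance adapted to the flow}

\begin{definition}
For $t\in J$ and $x\in N$ let
$$\delta_t(x)=\inf_s\Big(\frac{r(\phi^t_sx)}{\eps}+\frac{|s|}{L}\Big),$$
where $s$ runs over the times for which $\phi^t_sx$ is defined.
\end{definition}

\begin{lemma}\label{lem:delta}
The function $(t,x)\mapsto\delta_t(x)$ is Borel, and $\delta_t\leq r/\eps$. Moreover, whenever the points involved are defined:
\begin{enumerate}
\item $|\delta_t(\phi^t_sx)-\delta_t(x)|\leq|s|/L$;
\item $|\delta_t(\phi^Y_bx)-\delta_t(x)|\leq2|b|/\eps$;
\item $m\{\delta_t<\lambda\}\leq C\kappa\lambda^2$ for all $\lambda>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function is an infimum of continuous functions defined on open sets, so it is upper semicontinuous. The choice $s=0$ gives $\delta_t\leq r/\eps$.

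$\bullet$ The first point follows from a shift of the time variable.

$\bullet$ For the second, let $y=\phi^Y_bx$ and suppose first that $0<|b|<r(x)$. Take any $s$ for which $\phi^t_sx$ is defined. If $r(\phi^t_ux)>|b|$ for all $u$ between $0$ and $s$, then Lemma \ref{lem:flows}(4) and (F1) give
\begin{equation}\label{eq:follow}
\delta_t(y)\leq\frac{r(\phi^t_sx)+|b|}{\eps}+\frac{|s|}{L}.
\end{equation}
Otherwise, let $u_0$ be the first time, going from $0$ to $s$, at which $r(\phi^t_{u_0}x)=|b|$. We apply \eqref{eq:follow} at the times $u$ before $u_0$ and let $u$ tend to $u_0$. This gives $\delta_t(y)\leq2|b|/\eps+|s|/L$. In both cases
$$\delta_t(y)\leq\frac{r(\phi^t_sx)}{\eps}+\frac{|s|}{L}+\frac{2|b|}{\eps}.$$
The infimum over $s$ yields $\delta_t(y)\leq\delta_t(x)+2|b|/\eps$. For general $b$, the function $r$ has a positive minimum on the arc from $x$ to $y$, and we cut this arc into short pieces. Finally we exchange $x$ and $y$.

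$\bullet$ If $\delta_t(x)<\lambda$, then $r(\phi^t_sx)<\lambda\eps$ for some $|s|\leq\lambda L$. By Lemma \ref{lem:flows}(2), these points form a set of measure at most $4K\lambda^2(\eps^2+2B\eps L)\leq C\kappa\lambda^2$.
\end{proof}

\subsection{The cutoff}

Fix a $C^1$ function $\psi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, with $0\leq\psi'\leq2$. Let
$$\zeta(\lambda)=\psi\Big(\frac{\log_2\lambda}{n}\Big),\qquad \zeta(0)=0,\qquad w_t=\zeta\circ\delta_t .$$
Then $\zeta=0$ on $[0,2^n]$, $\zeta=1$ on $[4^n,\infty)$, and $0\leq\zeta'(\lambda)\leq3/(n\lambda)$.

\begin{lemma}\label{lem:cutoff}
The function $w_t$ vanishes on $\{r\leq4\eps\}$ and belongs to $\Dom(Y)\cap\Dom(Z_t)$. We have
$$\|1-w_t\|\leq4^n\sqrt{C\kappa},\qquad\|Z_tw_t\|\leq\frac6L\sqrt{\frac{C\kappa}{n}},\qquad\|Yw_t\|\leq\frac{12}{\eps}\sqrt{\frac{C\kappa}{n}} .$$
\end{lemma}

\begin{proof}
If $r\leq4\eps$, then $\delta_t\leq4\leq2^n$ and so $w_t=0$. The first inequality is Lemma \ref{lem:delta}(3) with $\lambda=4^n$. The same lemma gives
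$$\int(\zeta'\circ\delta_t)^2\,dm\leq\frac9{n^2}\sum_{j=n}^{2n-1}4^{-j}\,m\{\delta_t<2^{j+1}\}\leq\frac{36\,C\kappa}{n}.$$
Since $\zeta'$ is uniformly continuous, Lemma \ref{lem:delta}(1) shows that
$$|U^t_sw_t-w_t|\leq\frac{|s|}{L}\big(\zeta'\circ\delta_t+o(1)\big),$$
where $o(1)$ tends to $0$ uniformly as $s\to0$. Hence $w_t\in\Dom(Z_t)$ and $\|Z_tw_t\|\leq\|\zeta'\circ\delta_t\|/L$. The argument for $Y$ uses Lemma \ref{lem:delta}(2), with $2/\eps$ in place of $1/L$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reg}}

Let $\omega(\eps)=\sup_{|b|\leq\eps}\|U^Y_bf-f\|_J$. This quantity does not depend on $n$ or $\kappa$, and it tends to $0$ with $\eps$ by dominated convergence. Define
$$f^\eps_t=\frac1{2\eps}\int_{-\eps}^{\eps}U^Y_bf_t\,db,\qquad h_t=w_tf^\eps_t .$$
We have $|f^\eps_t|\leq1$ and $Yf^\eps_t=(U^Y_\eps f_t-U^Y_{-\eps}f_t)/(2\eps)$. Therefore
$$\|f^\eps-f\|_J\leq\omega(\eps),\qquad\|Yf^\eps\|_J\leq\omega(\eps)/\eps .$$
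For each composition operator $U$ we have
\begin{equation}\label{eq:leibniz}
Uh_t-h_t=(Uw_t-w_t)\,Uf^\eps_t+w_t\,(Uf^\eps_t-f^\eps_t).
\end{equation}

$\bullet$ Take $U=U^Y_b$. We get $h_t\in\Dom(Y)$ and $\|Yh_t\|\leq\|Yw_t\|+\|Yf^\eps_t\|$.

$\bullet$ Take $U=U^t_s$ with $|s|\leq\eps/B$. We claim that the last term of \eqref{eq:leibniz} vanishes almost everywhere. Indeed, if $w_t(x)\neq0$, then $r(x)>4\eps$. By Lemma \ref{lem:flows}(5) and the invariance of $f_t$, we get
$$f_t(\phi^Y_b\phi^t_sx)=f_t(\phi^t_s\phi^Y_bx)=f_t(\phi^Y_bx)$$
for almost every $(b,x)$ with $|b|\leq\eps$ and $w_t(x)\neq0$. Integration in $b$ proves the claim. So $h_t\in\Dom(Z_t)$ and $\|Z_th_t\|\leq\|Z_tw_t\|$.

$\bullet$ Each $h_t$ is thus regular. The function $(t,x)\mapsto h_t(x)$ is Borel, and $Yh$ and $Zh$ are measurable as limits of difference quotients. Put $C'=\sqrt{C|J|}$. Lemma \ref{lem:cutoff} and the relation $L=\kappa/\eps$ give
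$$\|Zh\|_J\leq\frac{6C'\eps}{\sqrt{\kappa n}},\qquad\|Yh\|_J\leq\frac1\eps\Big(12C'\sqrt{\frac\kappa n}+\omega(\eps)\Big).$$
So $h$ is admissible, and
$$\|Zh\|_J\,\|Yh\|_J\leq\frac{72\,C'^2}{n}+\frac{6C'\omega(\eps)}{\sqrt{\kappa n}},\qquad\|h-f\|_J\leq4^nC'\sqrt\kappa+\omega(\eps).$$
We first choose $n$ so that $72C'^2/n\leq\eta/2$, and then $\kappa$ so that $4^nC'\sqrt\kappa\leq\eta/2$. For $\eps$ small enough, both right sides are at most $\eta$. \qed

\subsection{Conclusion: proof of Proposition \ref{prop:main}}

$\bullet$ {\it Invariant functions.} Let $\varphi:N\to[-1,1]$ be Borel, and let $f_t=\Pi_{Z_t}\varphi$. By Lemma \ref{lem:borel} this family has a version to which Proposition \ref{prop:reg} applies. Let $h$ be the family it provides. Proposition \ref{prop:ineq} gives
$$\Big\|(U^Y_b-1)\int_Jh_t\,dt\Big\|=\Big\|\int_0^bU^Y_u\Big(\int_JYh_t\,dt\Big)du\Big\|\leq|b|\sqrt{2\pi\eta}.$$
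When $\eta\to0$, the function $\int_Jh_t\,dt$ tends to $\int_Jf_t\,dt$, which is therefore invariant under $\phi^Y$. In other words,
$$\int_J(1-\Pi_Y)\Pi_{Z_t}\varphi\,dt=0 .$$
This holds for every bounded interval $J$, so the integrand vanishes for almost every $t$. We let $\varphi$ run over a countable set which spans a dense subspace of $L^2(N)$, and we obtain
\begin{equation}\label{eq:proj}
(1-\Pi_Y)\Pi_Z=0
\end{equation}
for almost every $Z$ on the line $X+\R Y$. By Lemma \ref{lem:borel}, the set of $Z\in V$ for which \eqref{eq:proj} fails is Borel. Fubini's theorem shows that it has measure zero.

$\bullet$ {\it Eigenfunctions.} We apply the same result to the product system of Lemma \ref{lem:product}. It is then enough to show that $Z$ is good when \eqref{eq:proj} holds both on $N$ and on $N\times N$. Let $f$ be a complex valued eigenfunction of $\phi^Z$, with any eigenvalue. The function $f(x)\overline{f(y)}$ is invariant under the flow of $(Z,Z)$, hence under the flow of $(Y,Y)$. This means that
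$$U^Y_bf\otimes\overline{U^Y_bf}=f\otimes\bar f\quad\text{for all } b.$$
So $U^Y_bf=c(b)f$ with $|c(b)|=1$. The function $c$ is a continuous homomorphism, thus $f$ is an eigenfunction of $\phi^Y$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Computation of the eigenfunctions}\label{sec:eigen}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Suspension of a piecewise isometry}

Let $T$ be a piecewise isometry of $\Tor$. Let $\mathcal D$ be the complement in $\Tor$ of the pieces $P_i$, and let $\mathcal D'$ be the complement of their images. From $\Tor\times G\times[0,1]$ we remove $\mathcal D\times G\times\{1\}$ and $\mathcal D'\times G\times\{0\}$. Then we identify $(y,1)$ with $(\T_0y,0)$, where $y=(x,g)$.

We obtain a smooth manifold $N$, and the product measure is a smooth measure $m$ on it. Denote the last coordinate by $z$. For $(c,u)\in\R\times\R^d$ consider the vector field
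$$Z_{c,u}=c\,\partial_z+(gu)\cdot\nabla_x,\qquad\text{with norm } |c|+|u| .$$
It is well defined on $N$, because the gluing sends the frame $g$ to $A_ig$ and the tangent vector $gu$ to $A_igu$. These fields commute and have zero divergence. They form a vector space $V$. Finally let
$$r(x,g,z)=\min\Big\{\tfrac12,\ \ \operatorname{dist}(x,\mathcal D)+1-z,\ \ \operatorname{dist}(x,\mathcal D')+z\Big\}.$$

\begin{lemma}\label{lem:suspension}
$\;$
\begin{enumerate}
\item $(N,m,V,r)$ is a flat system.
\item Suppose that $Z_{1,v}$ is good for $Z_{0,u}$, and let $f$ be an eigenfunction of $\T_v$. Then there is $\beta\in\R$ such that $f\circ S_{bu}=e^{2\pi i\beta b}f$ for all $b$. If $f$ is invariant, then $\beta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
$\;$
\begin{enumerate}
\item For $x\in P_i$, both $\operatorname{dist}(x,\mathcal D)$ and $\operatorname{dist}(Tx,\mathcal D')$ are equal to the distance from $x$ to $\partial P_i$. So $r$ is compatible with the gluing. It is continuous and positive on $N$. Along $Z_{c,u}$, the coordinates $z$ and $x$ move with speeds $|c|$ and $|u|$, which gives (F1). The set $\{r\geq\eps\}$ is the image of a compact subset of $\Tor\times G\times[0,1]$, which gives (F2). The $\eps$-neighborhoods of $\mathcal D$ and $\mathcal D'$ have measure $O(\eps)$, which gives (F3).

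\item Let $f\circ\T_v=e^{i\alpha}f$, with $\alpha=0$ if $f$ is invariant. Define
$$F(y,z)=e^{i\alpha z}f(S_{(1-z)v}\,y).$$
We have $F(y,1)=e^{i\alpha}f(y)=F(\T_0y,0)$ for almost every $y$. Between two gluings, the point $S_{(1-z)v}\,y$ is constant along the flow of $Z_{1,v}$. Hence $F$ is an eigenfunction of this flow, and it is invariant if $\alpha=0$. By assumption the same is true for the flow of $Z_{0,u}$, which is $(y,z)\mapsto(S_{bu}y,z)$. As the maps $S_v$ commute with each other, the result follows. \qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of Theorems \ref{thm:pet} and \ref{thm:pwi}}

Let $u_1,\dots,u_d$ be the canonical basis of $\R^d$. By Proposition \ref{prop:main}, almost every field of $V$ is good for all the $Z_{0,u_j}$. A nonzero multiple of a good field is good, so this holds for $Z_{1,v}$ for almost every $v$. Fix such a $v$, and let $f$ be an eigenfunction of $\T_v$.

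By Lemma \ref{lem:suspension} there is $\xi\in\R^d$ such that $f\circ S_u=e_\xi(u)f$ for all $u\in\R^d$, and $\xi=0$ if $f$ is invariant. Write
$$f(x,g)=\sum_{\gamma\in\Lambda^*}c_\gamma(g)\,e_\gamma(x).$$
For almost every $g$ we get $c_\gamma(g)e_\gamma(gu)=c_\gamma(g)e_\xi(u)$ for all $\gamma$ and all $u\in\mathbb Q^d$. So $c_\gamma(g)=0$ unless $\gamma=g\xi$. Thus $f(x,g)=c(g)e_{g\xi}(x)$, where $c(g)=0$ if $g\xi\notin\Lambda^*$.

$\bullet$ If $f$ is invariant, then $f=c(g)$, and $c$ is invariant under the left translations by the $A_i$. These generate a dense subgroup of $G$, so $f$ is constant.

$\bullet$ In general $|f|$ is invariant, so it is a nonzero constant. Then $g\xi\in\Lambda^*$ for almost every $g$, and for every $g$ by continuity. So $f$ has the form \eqref{eq:affine}, and Lemma \ref{lem:affine}(1) finishes the proof of Theorem \ref{thm:pwi}.

$\bullet$ For a PET, Lemma \ref{lem:affine}(2) turns this into the first assertion of Theorem \ref{thm:pet}. The three properties are equivalent because a nonzero $\xi\in\Gamma(T)$ gives a nonconstant eigenfunction for every $v$.

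$\bullet$ It remains to treat a dense line $v_0+\R u$. By Proposition \ref{prop:main}(1), the field $Z_{1,v_0+tu}$ is good for $Z_{0,u}$ for almost every $t$. For such $t$, an eigenfunction $f$ of $T_{v_0+tu}$ satisfies $f(x+bu)=e^{2\pi i\beta b}f(x)$. Since the line is dense, the numbers $\xi\cdot u$ with $\xi\in\Lambda^*$ are pairwise distinct. So $f$ is a multiple of a single character $e_\xi$, and $\xi\in\Gamma(T)$ by Lemma \ref{lem:affine}. If $f$ is invariant, then $\beta=0$ and $\xi=0$. \qed

\subsection{Proof of Theorem \ref{thm:manifold} and Corollary \ref{cor:billiard}}

By Lemma \ref{lem:polyhedral}, a translation manifold with its constant vector fields is a flat system. So almost every $v$ is good for the $d$ coordinate fields. Let $f$ be an eigenfunction of the flow in such a direction. There is $\xi\in\R^d$ such that $\nabla f=2\pi i\,\xi f$ in each chart, in the sense of distributions. Hence $f$ is locally a constant multiple of $e_\xi$, and it vanishes nowhere because $N$ is connected. Following $f$ along closed paths, we see that $\xi$ has an integer scalar product with every period, and that $f$ has the announced form.

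Conversely, such a $\xi$ defines an eigenfunction for every $v$. A nonzero $\xi$ of this kind exists exactly when the periods are not dense. This proves the theorem.

Let $Q$ be a rational polyhedron. For a facet $F$, let $s_F$ be the reflection in $F$ and let $\sigma_F$ be its linear part. We use the classical unfolding: we take one copy $gQ$ for each $g\in G$, and we glue the facet $gF$ of $gQ$ to the facet $g\sigma_FF$ of $g\sigma_FQ$. After a triangulation of $Q$, this is a translation manifold $N$. Almost every $v$ has a trivial stabilizer in $G$, and then the billiard flow in the direction $v$ is isomorphic to the straight line flow on $N$.

Consider a closed path which starts in the copy $Q$ and crosses copies of $F_1,\dots,F_j$ in this order. Then $s_{F_1}\cdots s_{F_j}$ is a translation, and its vector is the period of the path. Every sequence of facets with $\sigma_{F_1}\cdots\sigma_{F_j}=\mathrm{Id}$ occurs, since the interior of $Q$ is connected. So the periods are the translations of $W$, and the corollary follows. \qed

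%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Families of PETs: proof of Theorem \ref{thm:family}}\label{sec:families}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Weak mixing}

Let $\xi\in\Lambda^*\setminus\{0\}$. By hypothesis, one of the affine functions $p\mapsto\xi\cdot(a_i(p)-a_j(p))$ takes a value which is not an integer. So the parameters $p$ with $\xi\in\Gamma(T^p)$ lie in countably many hyperplanes. It follows that $\Gamma(T^p)=\{0\}$ for a set of $p$ which is residual and has full measure. For these $p$, Theorem \ref{thm:pet} shows that $T^p_v$ is weakly mixing for almost every $v$.

The correlation of two continuous functions at a given time is continuous in $(p,v)$, by dominated convergence. Weak mixing is expressed by Ces\`aro limits of countably many such correlations, so it is a Borel condition on $(p,v)$. Fubini's theorem gives the first part of Theorem \ref{thm:family}.

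\subsection{Unique ergodicity}

It remains to show that, for a residual set of $p$, the map $T^p_v$ is uniquely ergodic for almost every $v\in\Tor$.

A {\bf chain} for $(p,v)$ is a sequence $x_0,\dots,x_{n-1}$ in $\Tor$ such that, for each $j<n-1$, there is an index $i$ with $x_j\in\overline{P_i(p)}$ and $x_{j+1}=x_j+a_i(p)+v$. Every orbit segment is a chain. For a continuous function $\varphi$ of integral zero, let
$$\Delta_n(p,v)=\max\Big|\frac1n\sum_{j<n}\varphi(x_j)\Big|,$$
the maximum being taken over the chains with $n$ terms.

The sequence $n\Delta_n$ is subadditive, so $\Delta_n$ converges to $\Delta=\inf_n\Delta_n$. A limit of chains is a chain for the limit parameter. Hence each $\Delta_n$ is upper semicontinuous, and so is $\Delta$. Since $\Delta$ is bounded, Fatou's lemma shows that
$$I_\varphi(p)=\int_\Tor\Delta(p,v)\,dv$$
is upper semicontinuous too.

\begin{lemma}
If $p\in\mathcal U$ is rational, then $I_\varphi(p)=0$.
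\end{lemma}

\begin{proof}
There is an integer $q\geq1$ with $qa_i(p)\in\Lambda$ for all $i$. For almost every $v$, the rotation of $\Tor$ by $qv$ is uniquely ergodic, and $T^p_v$ is ergodic by Theorem \ref{thm:pet}. Fix such a $v$. Take a sequence of chains whose lengths tend to infinity, and let $\nu$ be a weak limit of the empirical measures of the pairs $(x_j,x_{j+1})$. The two marginals of $\nu$ are the same measure $\mu$. It is enough to show that $\mu$ is the Lebesgue measure.

Multiplication by $q$ sends each chain to an orbit segment of the rotation, so it sends $\mu$ to the Lebesgue measure. For a Borel set $E$ we deduce
$$\mu(E)\leq\operatorname{Leb}(qE)\leq q^d\operatorname{Leb}(E).$$
In particular the boundaries of the pieces are $\mu$-null. So $\nu$ is carried by the graph of $T^p_v$, and $\mu$ is invariant. An absolutely continuous invariant probability measure of an ergodic map is the reference measure, so $\mu=\operatorname{Leb}$.
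\end{proof}

Each set $\{I_\varphi<1/j\}$ is thus open and dense, and $\{I_\varphi=0\}$ is residual. We intersect these sets over a countable dense family of functions $\varphi$. For $p$ in the intersection and almost every $v$, the Birkhoff averages of all these functions converge uniformly to $0$. So $T^p_v$ is uniquely ergodic. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{sec:examples}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The exchange of a square and a rectangle}

The maps of \cite{BB} are piecewise isometries of the torus with $\Lambda=(1+\theta)\Z\times\Z$. The linear part $A_1$ on the square is $(x,y)\mapsto(-y,\pm x)$, and the linear part $A_2$ on the rectangle is $(x,y)\mapsto(x,-y)$. For both signs, $G$ is the dihedral group of order $8$.

If $G\xi\subset\Lambda^*$, then both coordinates of $\xi$ lie in $\Z\cap(1+\theta)^{-1}\Z$. For irrational $\theta$ this forces $\xi=0$. Apart from the trivial one, the only homomorphism with $\chi(A_1)=\chi(A_2)$ takes the value $-1$ at both generators. So for every irrational $\theta$ and almost every $v$, the only eigenvalues of the framed map are $1$ and $-1$, and they are simple. For $v=0$, on the contrary, there are infinitely many periodic cells \cite{BB}.

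\subsection{Irrational piecewise rotations}

Let $T$ be a piecewise rotation of a two dimensional torus. If one of its angles is an irrational multiple of $\pi$, then $G=SO(2)$, and $G\xi\subset\Lambda^*$ forces $\xi=0$. For almost every $v$, the eigenfunctions of $\T_v$ then depend on the frame alone. This applies to the elliptic maps of \cite{Ashwin,AKT} at irrational angles.

If moreover two angles differ by an irrational multiple of $\pi$, then $\T_v$ is weakly mixing for almost every $v$, by Lemma \ref{lem:affine}(3). The same conclusion holds in dimension $d\geq3$ when $G=SO(d)$.

\subsection{Right-angled polyhedra}

Suppose that each facet of $Q$ is orthogonal to a coordinate axis. Then $W$ is a product of $d$ groups generated by reflections of a line. By Corollary \ref{cor:billiard}, the billiard is weakly mixing in almost every direction if and only if, for each axis, the distances between the hyperplanes of the facets orthogonal to it are not all commensurable.

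%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{AKT} R.~Adler, B.~Kitchens and C.~Tresser. Dynamics of non-ergodic piecewise affine maps of the torus. {\em Ergodic Theory Dynam. Systems} 21 (2001), 959--999.

\bibitem{AKY} I.~Alevy, R.~Kenyon and R.~Yi. A family of minimal and renormalizable rectangle exchange maps. arXiv:1803.06369.

\bibitem{ACF} F.~Arana-Herrera, J.~Chaika and G.~Forni. Weak mixing in rational billiards. arXiv:2410.11117.

\bibitem{Ashwin} P.~Ashwin. Elliptic behaviour in the sawtooth standard map. {\em Phys. Lett. A} 232 (1997), 409--416.

\bibitem{AF} A.~Avila and G.~Forni. Weak mixing for interval exchange transformations and translation flows. {\em Ann. of Math.} 165 (2007), 637--664.

\bibitem{BB} N.~B\'edaride and J.-F.~Bertazzon. An example of PET. Computation of the Hausdorff dimension of the aperiodic set. arXiv:1512.01632.

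\bibitem{Buzzi} J.~Buzzi. Piecewise isometries have zero topological entropy. {\em Ergodic Theory Dynam. Systems} 21 (2001), 1371--1377.

\bibitem{Carlson} F.~Carlson. Une in\'egalit\'e. {\em Ark. Mat. Astr. Fys.} 25B (1934).

\bibitem{Forni} G.~Forni. Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus. {\em Ann. of Math.} 146 (1997), 295--344.

\bibitem{FM} G.~Forni and N.~Moll. Cohomological equation for geodesic flows on flat surfaces. arXiv:2510.18128.

\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis. Regularity of the moments of the solution of a transport equation. {\em J. Funct. Anal.} 76 (1988), 110--125.

\bibitem{GH} E.~Gutkin and N.~Haydn. Topological entropy of polygon exchange transformations and polygonal billiards. {\em Ergodic Theory Dynam. Systems} 17 (1997), 849--867.

\bibitem{Haller} H.~Haller. Rectangle exchange transformations. {\em Monatsh. Math.} 91 (1981), 215--232.

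\bibitem{Hooper} W.~P.~Hooper. Renormalization of polygon exchange maps arising from corner percolation. {\em Invent. Math.} 191 (2013), 255--320.

\bibitem{Katok} A.~Katok. Interval exchange transformations and some special flows are not mixing. {\em Israel J. Math.} 35 (1980), 301--310.

\bibitem{Keane} M.~Keane. Interval exchange transformations. {\em Math. Z.} 141 (1975), 25--31.

\bibitem{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie. Ergodicity of billiard flows and quadratic differentials. {\em Ann. of Math.} 124 (1986), 293--311.

\bibitem{Masur} H.~Masur. Interval exchange transformations and measured foliations. {\em Ann. of Math.} 115 (1982), 169--200.

\bibitem{O1} OpenAI. Ergodicity of triangular billiards with an irrational angle. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{O2} OpenAI. Weak mixing of triangular billiards with an irrational angle. Preprint, October 2026, \texttt{github.com/openai/math}.

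\bibitem{PS} C.~Pugh and M.~Shub. Ergodic elements of ergodic actions. {\em Compositio Math.} 23 (1971), 115--122.

\bibitem{Schwartz} R.~E.~Schwartz. {\em The octagonal PETs}. Math. Surveys Monogr. 197, Amer. Math. Soc., 2014.

\bibitem{Veech} W.~A.~Veech. Gauss measures for transformations on the space of interval exchange maps. {\em Ann. of Math.} 115 (1982), 201--242.

\end{thebibliography}

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Measurability of the projections}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lemma}\label{lem:borel}
Let $(N,m,V,r)$ be a flat system and let $\varphi:N\to[-1,1]$ be Borel. There is a Borel function $f:V\times N\to[-1,1]$ such that $f(Z,\cdot)=\Pi_Z\varphi$ almost everywhere, for every $Z$. Consequently the set of $Z$ which satisfy \eqref{eq:proj} is Borel.
\end{lemma}

\begin{proof}
The pairs $(Z,x)$ for which $\phi^Z_sx$ is defined for all $s$ form a countable intersection of open sets. On this set let
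$$f(Z,x)=\limsup_{j\to\infty}\frac1j\int_0^j\varphi(\phi^Z_sx)\,ds,$$
and let $f=0$ elsewhere. This function is Borel, and it represents $\Pi_Z\varphi$ by Birkhoff's theorem. Condition \eqref{eq:proj} is the vanishing of countably many functions of the form $Z\mapsto\langle\Pi_Z\varphi,(1-\Pi_Y)\varphi'\rangle$, and these are Borel.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The singular set of a translation manifold}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lemma}\label{lem:polyhedral}
Let $N$ be a translation manifold, with its normalized volume $m$ and the space $V=\R^d$ of constant vector fields. Let $r(x)$ be the infimum of the lengths of the paths from $x$ to a removed face. Then $(N,m,V,r)$ is a flat system.
\end{lemma}

\begin{proof}
The function $r$ is $1$-Lipschitz on each closed polytope, compatible with the gluings, and zero on the removed faces. This gives continuity, (F1) and (F2).

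There is a constant $c>0$ with the following property: a point $y$ of a facet $F$, at distance $\rho$ from the relative boundary of $F$, is at distance at least $c\rho$ from the other facets of its polytope. Indeed, the distance to the hyperplane of another facet is an affine function on $F$, which is nonnegative and not identically zero. A path of length less than $c\rho$ starting at $y$ therefore stays in two half-balls glued along $F$. So $r(y)\geq c\rho$.

Now suppose that $r(x)<\eps$. Take a path of length less than $\eps$ from $x$ to a removed face. Let $y$ be its first point on the boundary of the polytope containing $x$. Then $|x-y|<\eps$ and $r(y)<\eps$. Hence $x$ is within $(1+1/c)\eps$ of a face of codimension two of its polytope. This shows that $r>0$ on $N$, and it proves (F3).
\end{proof}

\end{document}
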